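# Boost invariant black holes & the approach to hydrodynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the global structure of the geometries dual to boost invariant plasmas without assuming a late time expansion. For arbitrarily large smooth initial data containing an apparent horizon, we prove that the exterior of the horizon exists and is regular for all time. Every such solution is asymptotic to the Bjorken gradient expansion, to all orders, and two solutions with the same final entropy approach each other exponentially. An event horizon exists and lies strictly outside the apparent horizon, and the two areas increase to the same finite limit. The proof rests on a new H-function, whose growth rate is at least half the Navier–Stokes value however far the plasma is from equilibrium.

## 1 Introduction

The AdS/CFT correspondence turns the relaxation of a strongly coupled plasma into a problem of black hole dynamics. The standard example is the boost invariant expansion introduced by Bjorken to describe heavy ion collisions [1]. Its dual was found by Janik and Peschanski as a series at late proper time [2]. This series was later rewritten in ingoing coordinates [3], as an instance of the fluid-gravity correspondence [4].

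Figueras, Hubeny, Rangamani and Ross [5] asked where the horizons lie in flows which never become stationary. For the Bjorken series truncated at second order, they found a regular event horizon just outside the apparent horizon. For the conformal soliton they found an event horizon of divergent area and an apparent horizon of constant area. They concluded that the apparent horizon is the better measure of entropy, a view which has since gained support from coarse-graining [6] and from perturbative black hole mechanics [7].

Much more is now known about the Bjorken series. The perturbative study of its horizons was continued in [8]. The series was computed to very high order and found to diverge [9]. It has been completed to a transseries and interpreted as an attractor [10]. Numerical evolutions of many initial states approach it [11, 12].

These results leave a basic question open. A truncation of a divergent series does not solve Einstein's equations, and an event horizon depends on the infinite future, which no simulation reaches. As far as we know, it has not been proved that exact solutions stay regular, produce finite entropy, or approach the series. The closest theorems we know are those of Holzegel and Smulevici [13] and Dunn and Warnick [14]. They concern small symmetric perturbations of static AdS black holes, with time-independent boundary conditions.

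In this paper we answer the question for all smooth boost invariant data with an apparent horizon, of any size. The second order picture of [5] then becomes a theorem about exact spacetimes, valid to all orders. The series and its low order coefficients are of course known. What is new is that every solution obeys it.

The main tool is an exact identity for a radial integral of the Hawking mass. It bounds the dissipation outside the black hole by the growth of the apparent horizon. Energy balance in turn bounds that growth by the work done on the plasma, and the two bounds close without any smallness assumption. We borrow several general ideas: integral identities for the mass function from Christodoulou [15], the red-shift as a source of decay from Dafermos and Rodnianski [16], Hardy inequalities and renormalised masses from [13, 14], and damping in high Sobolev norms from Warnick [17].

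We set up the problem and state the result in §2. In §3 we bound the area of the apparent horizon. In §4 we obtain the late time geometry and construct the event horizon, and §5 is a discussion. Two appendices contain the Sobolev estimates and the local existence argument.

## 2 Boost invariant flow

### 2.1 Bjorken hydrodynamics

The plasma is invariant under shifts of the rapidity $y$ and under Euclidean motions of the transverse plane. It helps to factor the volume expansion out of the flat metric:

$$
-d\tau^2+\tau^2dy^2+dx_\perp^2=\tau^{2/3}\left(-dv^2+e^{-2b}dy^2+e^{b}dx_\perp^2\right),\qquad v=\tfrac32\tau^{2/3},\quad b=-\ln\tfrac{2v}{3}. \tag{2.1}
$$

In the rescaled frame the plasma is sheared at constant volume, at a rate $1/v$. The total strain is infinite, but the rate is square integrable. A conformal Navier–Stokes fluid with energy density $\varepsilon$ and viscosity $\eta$ obeys

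$$
\partial_\tau(\tau^{4/3}\varepsilon)=\tfrac43\,\eta\,\tau^{-2/3}. \tag{2.2}
$$

### 2.2 The gravity dual in area coordinates

We set the AdS$_5$ radius to one and use ingoing coordinates in which $r^3$ is the area per unit rapidity and transverse area:

$$
ds^2=-NF\,dv^2+2N\,dv\,dr+r^2\left(e^{-2B}dy^2+e^{B}dx_\perp^2\right). \tag{2.3}
$$

The functions $N,F,B$ depend on $(v,r)$. Subscripts $v,r$ denote partial derivatives and a dot denotes $d/dv$. Define

$$
D=\partial_v+\tfrac12F\partial_r,\qquad P=DB,\qquad Q=r^2F,\qquad m=r^4-Q/N .
$$

Thus $D$ is the outgoing null derivative and $m$ is the Hawking mass. Einstein's equations, given in affine gauge in [11], become

$$
N_r=\tfrac12rNB_r^2,\qquad Q_r=4r^3N,\qquad rP_r+\tfrac32P=-\tfrac34FB_r,\qquad Dm=\frac{r^3P^2}{N}, \tag{2.4}
$$

together with

$$
\partial_r(D\ln N)=-r^2NB_r^2-\tfrac32B_rP . \tag{2.5}
$$

Equation (2.5) follows from the first three of (2.4) on using $[\partial_r,D]=\frac12F_r\partial_r$. The same three give $\partial_r(NDm-r^3P^2)=0$, so the fourth need only be imposed at one radius. With $J=r^3(B_v+FB_r)$ we also have

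$$
m_r=\frac{r^3FB_r^2}{2N},\qquad m_v=\frac{r^3}{N}\left(P^2-\tfrac14F^2B_r^2\right)=\frac{B_vJ}{N},\qquad (r^3B_r)_v+J_r=0. \tag{2.6}
$$

A star will denote pure AdS, with metric $-R^2d\tau^2+2d\tau dR+(1+R\tau)^2dy^2+R^2dx_\perp^2$. In terms of $\chi=1/(R\tau)$,

$$
\zeta\equiv\frac1{rv}=\frac{2\chi}{3(1+\chi)^{1/3}},\quad B_*=b-\tfrac23\ln(1+\chi),\quad N_*=\frac{3(1+\chi)^{2/3}}{3+2\chi},\quad \frac{F_*}{r^2}=\frac{3+4\chi}{3(1+\chi)^{4/3}} . \tag{2.7}
$$

Hence $B_*-b$, $N_*$ and $F_*/r^2$ are smooth functions of $\zeta\ge0$. Their expansions begin $-\zeta$, $1-\zeta^2/4$ and $1-\zeta^2/2$.

The flat boundary metric fixes $B$ through order $r^{-3}$. We impose the usual boundary conditions: $N\to1$, and

$$
\phi\equiv B-B_*\ \text{ is smooth in }(v,1/r),\qquad \phi=O(r^{-4}). \tag{2.8}
$$

Then $N-N_*=O(r^{-5})$, and the boundary energy density is

$$
\varepsilon=\frac{3E}{16\pi G\,\tau^{4/3}},\qquad E=\lim_{r\to\infty}(Q_*-Q)=\lim_{r\to\infty}(m-m_*). \tag{2.9}
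$$

### 2.3 Initial data and statement of the result

The outgoing expansion of a symmetry orbit has the sign of $Q$, which increases with $r$. Each slice therefore contains at most one marginally trapped orbit. We call it the apparent horizon, $r=a(v)$. Outside it, (2.4) gives

$$
N=\exp\left(-\tfrac12\int_r^\infty r'B_r^2\,dr'\right),\qquad Q=\int_a^r4r'^3N\,dr',\qquad \dot a=\left.\frac{P^2}{4N}\right|_{r=a}. \tag{2.10}
$$

The last relation is the fourth of (2.4) at $r=a$, where $m=a^4$ and $m_r=0$. The free data at a time $v_0>0$ are thus a radius $a_0>0$ and a profile $\phi_0$ on $r\ge a_0$.

**Theorem.** *Let $v_0,a_0>0$, and let $\phi_0$ be smooth in $1/r$ and $O(r^{-4})$.*

1. *There is a unique solution obeying (2.8) with these data, and it is smooth on the whole region $v\ge v_0$, $r\ge a(v)$.*
2. *The radius $a$ is non-decreasing and has a finite limit $w$. There is an event horizon $r=r_E(v)$, with $a<r_E<w$ at all times, and*
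$$r_E-a=\frac1{8wv^2}+O(v^{-3}).$$
3. *The quantities $a/w$, $r_E/w$, $E/w^4$ and $\phi$ have asymptotic expansions to all orders in $1/(wv)$, with coefficients independent of the data. Here $\phi$ is regarded as a function of $z=a/r$, and its expansion holds in every $C^k([0,1])$. For two solutions with the same $w$, the differences in $a$, $E$ and $\phi$ are $O(e^{-cv})$ for some $c>0$.*
4. *The function $\rho(v)$ defined in (3.2) by the data on a single slice satisfies $\rho\le a$, $\dot\rho\ge1/(8v^2)$ and $\rho\to w$.*

## 3 The apparent horizon far from equilibrium

Consider a solution on any interval $v_0\le v<v_1$. In this section, positive constants $c,C$ depend on the initial data but not on $v_1$. Radial integrals run from $a$ to $\infty$ unless limits are shown.

### 3.1 A lower bound on entropy production

The third of (2.4) says $\frac12FB_r=-P-\frac23rP_r$. Substituting this into $m_v$ and using the equation for $N_r$, we find

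$$
\frac{m_v}{r^4}=-\frac23\left(\frac{P^2}{N}\right)_r-\frac rN\left(\frac49P_r^2+\frac13B_r^2P^2\right). \tag{3.1}
$$

The total derivative is known at both ends. At the horizon $P^2/N=4\dot a$, and at infinity (2.7) gives $P\to-1/(2v)$. Define

$$
\rho=a-\frac34\int\frac{m-a^4}{r^4}\,dr=\frac54a-\frac34\int\frac m{r^4}\,dr . \tag{3.2}
$$

The integral converges and may be differentiated, because $m/r^2$ is smooth in $(v,1/r)$. The terms in $\dot a$ cancel, leaving

$$
\dot\rho=\frac1{8v^2}+\int\frac rN\left(\frac13P_r^2+\frac14B_r^2P^2\right)dr . \tag{3.3}
$$

Since $m_r\ge0$ outside the horizon, we also have $\rho\le a$. The time integral of the positive terms in (3.3) is therefore controlled by the horizon radius.

### 3.2 The red-shift

For large data $N$ can be very small near the horizon. We measure this by

$$
L=-\ln N(v,a)=\tfrac12\int rB_r^2\,dr .
$$

Let $Y=\int r^2NB_r^2\,dr$ and $Z=\int P^2/(r^2N)\,dr$. Integrating (2.5), with $D\ln N\to0$ at infinity, gives

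$$
\dot L+\tfrac12a\dot a\,B_r^2\big|_{a}=-Y-\tfrac32\int B_rP\,dr\le-\tfrac12Y+\tfrac98Z .
$$

The first of (2.4) gives $Y=2\int rN_r\,dr\ge2a(1-e^{-L})$. For $Z$ we integrate by parts and use the fact that $1/N$ decreases outwards:

$$
Z\le\frac{4\dot a}{a}+2\int\frac{|PP_r|}{rN}\,dr\le\frac{4\dot a}a+\frac Z2+2\int\frac{P_r^2}N\,dr .
$$

By (3.3), $Z\le(8\dot a+12\dot\rho)/a$. Hence

$$
\dot L+a(1-e^{-L})+\tfrac12a\dot a\,B_r^2\big|_a\le\frac{18\dot a+27\dot\rho}{2a}. \tag{3.4}
$$

Because $\rho\le a$, we have $\int\dot\rho/a\,dv=[\rho/a]+\int\rho\dot a/a^2\,dv\le C+\ln(a/a_0)$. Integrating (3.4) then yields

$$
L(v)+\int_{v_0}^va\dot a\,B_r^2\big|_a\,dv'\le C\Lambda,\qquad\Lambda\equiv1+\ln\frac{a(v)}{a_0}. \tag{3.5}
$$

We will often use the fact that any power of $\Lambda$ is bounded by a constant times any positive power of $a$.

### 3.3 An upper bound on the area

We now use energy balance. The energy $E$ is not directly useful, because it contains a term linear in $\phi$. We subtract this term, show that the remainder controls the solution, and bound its growth.

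Write $\xi=\partial_vB_*$. Outside the horizon $\zeta\le1/(a_0v_0)$. So $N_*$ and $F_*/r^2$ lie between $c$ and $1$, and

$$
|\xi|\le\frac Cv,\qquad|B_{*r}|\le\frac C{vr^2},\qquad|\xi_r|\le\frac C{v^2r^2},\qquad|F_{*v}|\le\frac C{v^3}. \tag{3.6}
$$

From (2.10), $N=N_*e^{-\ell-\lambda}$, where

$$
\ell(r)=\int_r^\infty r'B_{*r}\phi_r\,dr',\qquad\lambda(r)=\tfrac12\int_r^\infty r'\phi_r^2\,dr' .
$$

We measure the size of the solution by

$$
W=\int r^5\phi_r^2\,dr,\qquad U=a^4+\int4r^3(1-e^{-\lambda})\,dr .
$$

Equation (3.5) and the Cauchy–Schwarz inequality give

$$
\lambda\le\min\left(C\Lambda,\,W/r^4\right),\qquad|\ell|\le C\sqrt\lambda/r\le C,\qquad W\le C\Lambda U. \tag{3.7}
$$

For the last inequality, use $W=2a^4\lambda(a)+8\int r^3\lambda\,dr$ and $\lambda\le(1+\lambda)(1-e^{-\lambda})$.

**The subtracted energy:** Let

$$
K=\int\mathcal K\,dr,\qquad\mathcal K=r^3F_*B_{*r}\phi_r=-Q_*\ell_r .
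$$

We have $E=Q_*(a)+\int4r^3(N_*-N)\,dr$. Integrating $K$ by parts gives

$$
E-K=Q_*(a)\big(1-\ell(a)\big)+\int4r^3N_*\left(1-\ell-e^{-\ell-\lambda}\right)dr .
$$

As $\ell$ is bounded, the last bracket is at least $c(1-e^{-\lambda})-C\ell^2$. By (3.7),

$$
\int r^3\ell^2\,dr\le C\int_0^\infty r\min(\Lambda,W/r^4)\,dr=C\sqrt{\Lambda W},\qquad Q_*(a)|\ell(a)|\le Ca^3\sqrt\Lambda .
$$

Since $a^4\le U$, both errors are at most $CU^{7/8}$. Thus

$$
E-K\ge cU-CU^{7/8}. \tag{3.8}
$$

**Its rate of change:** Put $\tilde J=J-J_*$. The formula for $m_v$ in (2.6) gives $\dot E=\lim_{r\to\infty}\xi\tilde J$. The conservation law in (2.6) gives $r^3\phi_{rv}=-\tilde J_r$ and $J_{*r}=-r^3\xi_r$. Differentiating $\mathcal K=(J_*-r^3\xi)\phi_r$, we obtain

$$
\mathcal K_v=(J_*\phi_v+\xi\tilde J)_r+r^3F_{*v}B_{*r}\phi_r-r\xi_r(Q-Q_*)B_r .
$$

At infinity $J_*\phi_v\to0$, so the boundary term there cancels $\dot E$:

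$$
\frac{d}{dv}(E-K)=\Big[J_*\phi_v+\xi\tilde J+\dot a\mathcal K\Big]_{r=a}-\int r^3F_{*v}B_{*r}\phi_r\,dr+\int r\xi_r(Q-Q_*)B_r\,dr. \tag{3.9}
$$

On the horizon $\phi_v=P-\xi$, $J=a^3P$, $|J_*|\le Ca^3/v$ and $P^2\le4\dot a$. The bracket is therefore at most

$$
Ca^3\left(\frac{\sqrt{\dot a}}v+\frac1{v^2}+\dot a\,|B_r|\right)+Ca\dot a .
$$

Its time integral is at most $Ca^{7/2}+Ca^3\sqrt\Lambda\le CU^{7/8}$. Here we used Cauchy–Schwarz, with $\int dv/v^2<\infty$ for the first term and (3.5) for the third.

By (3.6), the first integral in (3.9) is at most $C\sqrt W/v^4$. For the second, $|N-N_*|\le C(\lambda+|\ell|)$ and (3.7) imply

$$
|Q-Q_*|\le C\left(a^4+W+r\sqrt W\right).
$$

We also have $\int|B_r|\,dr/r\le C\sqrt\Lambda/a$ and $\int|B_r|\,dr\le C+\sqrt W/a^2$. The two integrals together are thus at most

$$
\frac C{v^2}\left(\frac{\Lambda^{3/2}U}{a}+\sqrt{\Lambda U}+\frac{\Lambda U}{a^2}\right)\le\frac{CU}{v^2}.
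$$

Integrating (3.9) and using (3.8), we arrive at

$$
U(v)\le C+CU(v)^{7/8}+C\int_{v_0}^v\frac{U(v')}{v'^2}\,dv' .
$$

The sublinear term can be absorbed on the left, and Grönwall's inequality bounds $U$. With (3.5) and (3.7), this shows that for as long as the solution exists,

$$
a+L+W\le C. \tag{3.10}
$$

## 4 The late time geometry

### 4.1 Global existence

We fix the horizon at unit coordinate distance from the boundary by setting

$$
z=\frac ar,\qquad dt=a\,dv,\qquad s=\frac1{av},\qquad\gamma=\frac{d\ln a}{dt},\qquad f=\frac F{r^2},\qquad p=\frac Pa .
$$

The variable $s$ is the Knudsen number, and $\zeta=sz$. A prime now denotes $\partial_z$. We write

$$
\theta=z\partial_z,\qquad(\theta+\sigma)^{-1}g(z)=\int_0^1x^{\sigma-1}g(xz)\,dx .
$$

Let $g=fB'-f_*B_*'$, which is $O(z^3)$. Subtracting its vacuum counterpart from the third of (2.4) gives $(\theta-\frac32)(p-p_*)=-\frac34g$. The homogeneous solution $z^{3/2}$ is not smooth, so

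$$
p=p_*-\tfrac34(\theta-\tfrac32)^{-1}g,\qquad\gamma=\frac{p(1)^2}{4N(1)}. \tag{4.1}
$$

By the definition of $P$ we also have $p-p_*=\phi_t+\gamma\theta\phi-\frac12g$. Einstein's equations therefore reduce to the autonomous system

$$
\phi_t=\mathcal V(\phi,s)\equiv\mathcal Tg-\gamma\theta\phi,\qquad s_t=-s^2-\gamma s,\qquad\mathcal T\equiv\tfrac12-\tfrac34(\theta-\tfrac32)^{-1}. \tag{4.2}
$$

Since $\mathcal Tz^3=0$, the condition $\phi=O(z^4)$ is preserved. Conversely, a solution of (4.2) gives a solution of (2.4) on integrating $d\ln a/dt=\gamma$ and setting $v=1/(as)$.

Let $X^k$ be the subspace of $H^k(0,1)$ on which $\phi$ and its first three derivatives vanish at $z=0$. Let $\|\cdot\|$ be the $L^2$ norm, and put $\mu=\|\phi'\|+s$. Appendix A proves the following for each $k\ge5$.

First, $f\in C^k$, $\gamma\in\mathbb R$ and $\mathcal V\in X^{k-1}$ depend smoothly on $(\phi,s)\in X^k\times[0,\infty)$, with derivatives bounded on bounded sets. Second, $X^k$ has an inner product, equivalent to the usual one, for which

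$$
(\phi,\mathcal V)_k\le(-c+C\gamma+C\mu^2)\|\phi\|_k^2+Cs\|\phi\|_k . \tag{4.3}
$$

Here $c$ depends only on $k$, and $C$ only on $k$ and an upper bound for $\mu$. Third, for $\delta=\phi-\Psi$ and $(\phi,\Psi,s)$ in a bounded set,

$$
\big(\delta,\mathcal V(\phi,s)-\mathcal V(\Psi,s)\big)_k\le\big[-c+C(\|\phi\|_k+\|\Psi\|_{k+1}+s)\big]\|\delta\|_k^2 . \tag{4.4}
$$

Both inequalities apply to functions in $X^{k+1}$. Appendix B shows that a unique smooth solution exists locally, and continues as long as $\|\phi\|_6$ and $1/s$ stay bounded.

Now (3.10) bounds $\|\phi'\|^2\le W/a^4$ and $\int\gamma\,dt=\ln(a/a_0)$. By (4.3), no norm of $\phi$ can diverge in finite time, and neither can $1/s=av$. The solution is therefore global, and $a$ has a finite limit $w$.

The right side of (3.4) is now integrable, because $a$ and $\rho$ are monotone and bounded. Since $L$ is bounded, $a(1-e^{-L})\ge cL$. It follows that $L\to0$, and hence that $\int r\phi_r^2\,dr\to0$. Hölder's inequality gives

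$$
a\|\phi'\|^2=\int r^2\phi_r^2\,dr\le\left(\int r\phi_r^2\,dr\right)^{3/4}W^{1/4}\longrightarrow0 .
$$

Thus $\mu\to0$. From (4.2) and (4.3),

$$
\frac d{dt}\frac{\|\phi\|_k}s\le(-c+C\gamma+C\mu^2+s)\frac{\|\phi\|_k}s+C .
$$

As $\gamma$ is integrable, we conclude that for every $k$

$$
\|\phi\|_k\le C_ks,\qquad\gamma=O(s^2),\qquad\frac{d}{dt}\frac1s\to1. \tag{4.5}
$$

In particular $N\to1$, $B-b\to0$ and $f\to f_0\equiv1-z^4$, with all derivatives. Up to constant rescalings of $y$ and $x_\perp$, the geometry in a late time window of fixed length converges to the static black brane. Its curvature invariants are uniformly bounded on and outside the apparent horizon.

### 4.2 The gradient expansion as an attractor

A curve $\Psi(s)$ is a trajectory of (4.2) when its residual

$$
\mathcal R=\mathcal V(\Psi,s)+\big(s^2+s\gamma(\Psi,s)\big)\partial_s\Psi
$$

vanishes. We first solve $\mathcal R=0$ by a formal series $\sum_{j\ge1}s^j\Phi_j(z)$. The linearisation of $\mathcal V$ in $\phi$ at $(0,0)$ is

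$$
\mathcal A\phi=\mathcal T(f_0\phi').
$$

At order $s^j$ we must solve $\mathcal A\Phi_j=\varphi_j$, where $\varphi_j$ is smooth, $O(z^4)$, and determined by lower orders. This is equivalent to

$$
f_0\Phi_j'=2(\theta-3)^{-1}(\theta-\tfrac32)\varphi_j+c_jz^3 .
$$

Exactly one constant $c_j$ makes the right side vanish at $z=1$. So there is a unique smooth formal solution. It is the series of [2, 3] in our gauge.

Next take any curve with $\|\Psi\|_{k+1}+s^2\|\partial_s\Psi\|_k\le Cs$. Along an exact solution, $\delta=\phi-\Psi(s)$ obeys

$$
\delta_t=\mathcal V(\phi,s)-\mathcal V(\Psi,s)+s\big(\gamma(\phi,s)-\gamma(\Psi,s)\big)\partial_s\Psi+\mathcal R .
$$

The function $\gamma$ vanishes quadratically at the origin, so the difference of its two values is at most $Cs\|\delta\|_k$. By (4.4) and (4.5),

$$
\frac d{dt}\|\delta\|_k\le(-c+Cs)\|\delta\|_k+\|\mathcal R\|_k. \tag{4.6}
$$

We apply this twice. If $\Psi$ is the series truncated at order $n$, then $\mathcal R=O(s^{n+1})$. Since $s_t/s\to0$, we obtain

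$$
\Big\|\phi-\sum_{j=1}^ns^j\Phi_j\Big\|_k\le C_{k,n}\,s^{n+1}. \tag{4.7}
$$

This expansion may be differentiated in time, because (4.2) expresses time derivatives as smooth functions of $(\phi,s)$.

If $\Psi$ is a second exact solution, parametrised by its own $s$, then (4.2) and (4.5) give the required bounds, and $\mathcal R=0$. Two solutions therefore differ by $O(e^{-c/s})$ at equal $s$.

To return to the boundary time, integrate $d\ln a/ds$:

$$
\ln\frac wa=\int_0^s\frac{\gamma\,d\tilde s}{\tilde s(\tilde s+\gamma)},\qquad\frac1{wv}=\frac aw\,s .
$$

By (4.7), $\gamma$ has a universal expansion starting at $s^2$. Hence $s$, $a/w$ and $\phi$ have universal expansions in $1/(wv)$. So does $E/w^4$, since

$$
E=a^4\left[f_*(1)-4\int_0^1\frac{N-N_*}{z^5}\,dz\right]=a^4\big(1+O(s^2)\big). \tag{4.8}
$$

For two solutions, the maps $s\mapsto1/(wv)$ differ by $O(e^{-c/s})$ and have derivatives tending to one. If the solutions share the same $w$, their values of $s$ at equal $v$ thus differ by $O(e^{-cv})$. Since $\partial_s\phi=O(1/s)$, the same holds for $\phi$, $a$ and $E$, after decreasing $c$.

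**The first coefficients:** At order $s$ we have $g=s(f_0\Phi_1'+z^4)$ and $\mathcal Tg=0$. Regularity at $z=1$ then forces $g=sz^3$. Therefore $B=b+sB_1+O(s^2)$, with

$$
B_1'=-\frac{1-z^3}{1-z^4},\qquad B_1(1)=-\alpha,\qquad\alpha=\frac\pi8+\frac34\ln2 .
$$

On the horizon $p=(\partial_t+\gamma\theta)B=-s+\alpha s^2+O(s^3)$ and $N=1+O(s^2)$. Equation (2.10) gives

$$
\dot a=\frac1{4v^2}-\frac{\alpha}{2wv^3}+O(v^{-4}),\qquad a=w-\frac1{4v}+\frac\alpha{4wv^2}+O(v^{-3}). \tag{4.9}
$$

In particular $a<w$ at every finite time.

### 4.3 Event horizon for the exact spacetime

Future directed causal curves obey $dv\ge0$ and $dr\le\frac12F\,dv$. A point is therefore visible from the boundary exactly when the outgoing ray $\dot r=F/2$ through it reaches infinity. By (2.10) and (3.10),

$$
c\,(r^2-a^4/r^2)\le F\le r^2-a^4/r^2 .
$$

Consequently any ray which reaches $r=w$ escapes in finite time.

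Along a ray, $\Delta=r-a$ satisfies

$$
\dot\Delta=\kappa\Delta-\dot a,\qquad\kappa\equiv\frac{F}{2(r-a)}=\frac{af}{2z(1-z)}, \tag{4.10}
$$

with $c\le\kappa\le C$ for $a\le r\le w$. Trace the ray through $(V,w)$ backwards. Since $\dot a\ge0$, it keeps $\Delta>0$ all the way to $v_0$.

Rays do not cross, so as $V\to\infty$ these rays decrease to a limiting ray $r_E(v)$, with $a\le r_E\le w$. Every point outside $r_E$ lies outside some escaping ray and is visible. No point on or inside $r_E$ is visible. Thus $r_E$ is the event horizon.

Because $\Delta$ is bounded on this ray, (4.10) integrates to

$$
r_E(v)-a(v)=\int_v^\infty\dot a(v')\exp\left(-\int_v^{v'}\kappa\,dv''\right)dv' . \tag{4.11}
$$

This is strictly positive by (4.9). Hence $\dot r_E>0$, and so $r_E<w$.

On $a\le r\le w$ we have $\kappa=2w+O(1/v)$, and therefore

$$
r_E-a=\frac1{8wv^2}+O(v^{-3}). \tag{4.12}
$$

Higher orders follow by induction. An expansion of $r_E$ with error $O(v^{-j})$ gives one for $\kappa$ with the same error. Inserting the truncated series in (4.11) and integrating by parts gives $r_E$ with error $O(v^{-j-2})$. This completes parts 1–3 of the theorem.

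In the affine coordinate of [5], the gap (4.12) is $\tau^{-5/3}/(18w)$ at leading order. This agrees with the difference of the second order coefficients found there.

### 4.4 Horizon areas & field theory entropy

In terms of proper time, (4.8), (4.9) and (4.12) give

$$
\begin{aligned}
a^3&=w^3\left[1-\frac1{2w\tau^{2/3}}+\frac{2+\pi+6\ln2}{24w^2\tau^{4/3}}+O(\tau^{-2})\right],\qquad r_E^3-a^3=\frac w{6\tau^{4/3}}+O(\tau^{-2}),\\
\varepsilon&=\frac{3w^4}{16\pi G\,\tau^{4/3}}\left[1-\frac2{3w\tau^{2/3}}+O(\tau^{-4/3})\right].
\end{aligned}
$$

These are the familiar perturbative expressions [3, 8, 11], now established for every solution. The two horizon entropies and the thermodynamic entropy $E^{3/4}/4G$ all tend to $w^3/4G$. Comparison with (2.2) gives $\eta=w^3/(16\pi G\tau)$, which is $1/4\pi$ times the entropy density.

The convergence in (4.5) also gives

$$
\int\frac m{r^4}\,dr=a\int_0^1\left(1-\frac fN\right)\frac{dz}{z^2}\longrightarrow\frac w3 .
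$$

Hence $\rho\to w$, which completes part 4. At all times we then have

$$
\rho\le a<r_E<w,\qquad w\ge\rho(v)+\frac1{8v}. \tag{4.13}
$$

The second inequality bounds the final entropy from below using the data on any one slice. The growth of the apparent horizon can stall far from equilibrium [18]. By contrast, $\dot\rho$ is always at least half the Navier–Stokes rate $1/(4v^2)$.

**Other conformal frames:** Following [5], we may place the same state in a frame which covers only part of the boundary. Multiply (2.1) by $(\tau_1-\tau)^{-2}$, so that infinite proper time elapses before a finite $v=v_1$. The apparent horizon is unchanged.

The event horizon of this frame is the ray reaching the boundary at $v_1$. Along it $d(1/r)/dv\to-\frac12$, so its area diverges as $8/(v_1-v)^3$. Each of our solutions thus gives a dissipative counterpart of the conformal soliton, with divergent event horizon area and bounded apparent horizon area. A similar separation of horizons is known for de Sitter boundaries [19].

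## 5 Discussion

We have shown that every smooth boost invariant state with an apparent horizon becomes a Bjorken fluid. Up to exponentially small terms, it remembers only one number, its final entropy. The exterior is regular throughout, and the event horizon encloses the apparent horizon at early times as well as late ones.

This sharpens the contrast between the two examples of [5]. Within our class, no initial state can keep the two horizon areas apart in the Minkowski frame. In a homogeneous conformal frame, the event horizon area is bounded if and only if the frame extends to $v=\infty$. The apparent horizon area is bounded in either case, as an entropy should be.

The assumption of an initial horizon has a simple form. Suppose a profile $B$ is given on all of $r>0$, and $E$ is chosen freely. Then $Q=Q_*-E+\int_r^\infty4r'^3(N_*-N)\,dr'$, so a horizon is present exactly when

$$
E>\int_0^\infty4r^3(N_*-N)\,dr .
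$$

We make no claim about data at or below this threshold, or about the interior of the apparent horizon. Our exponential rate is not sharp; one expects the sharp rate to be set by the lowest quasinormal mode [9, 10].

Finally, the symmetry singles out our apparent horizon, so the foliation dependence raised in [5] remains open for general flows. It would be interesting to know whether (3.3) has an analogue with transverse gradients.

## Appendix A: Sobolev estimates

Fix $k\ge5$. We work with smooth functions, and the estimates extend by density. The operator $(\theta+\sigma)^{-1}$ has norm at most $1/\sigma$ on $C^0$ for $\sigma>0$, and at most $1/(\sigma-\frac12)$ on $L^2$ for $\sigma>\frac12$. Also

$$
\partial_z^j(\theta+\sigma)^{-1}=(\theta+\sigma+j)^{-1}\partial_z^j .
$$

Hence, for $j\ge4$, $\mathcal T$ maps the $O(z^3)$ functions in $H^j$ boundedly into $X^j$.

**The metric coefficients:** Put $u=f-f_0$ and $q=NB'^2$. The radial equations are

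$$
N'=-\tfrac12zq,\qquad(\theta-4)u=2\int_0^zx\,q(x)\,dx,\qquad u(1)=0 .
$$

The only possible failure of smoothness in $u$ is a term $z^4\ln z$ proportional to $q''(0)$. It is absent because $q-q_*=O(z^3)$ and $f_*$ is smooth.

The source for $u$ is at most $2z\|q\|_{L^1}$. Integrating from $z=1$ gives $|u|\le\frac23z\|q\|_{L^1}$, and then $|u'|\le5\|q\|_{L^1}$. Differentiating $k$ times gives

$$
u^{(k)}=2q^{(k-2)}+6(\theta+k-4)^{-1}q^{(k-2)} .
$$

So $q\mapsto u$ is a bounded linear map from $\{q\in C^{k-2}:q''(0)=0\}$ to $C^k$. Since $H^k\subset C^{k-1}$, the smooth dependence claimed in §4.1 follows.

Each term of $q^{(k-2)}$ is $N$ times a polynomial in $z$ times a product $\prod_{i=1}^{2j}\partial_z^{n_i}B'$, with $j\ge1$ and $\sum n_i\le k-1-j$. The Gagliardo–Nirenberg inequality gives

$$
\|\partial_z^nB'\|_\infty\le C\|B'\|^{1-\vartheta}\|B'\|_{H^{k-1}}^{\vartheta},\qquad\vartheta=\frac{n+1/2}{k-1}.
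$$

The exponents $\vartheta$ in each product sum to at most one. For bounded $\mu$ we therefore have

$$
\|u\|_{C^1}\le C\mu^2,\qquad\|u\|_{C^k}\le C\mu\,(\|\phi\|_{H^k}+s). \tag{A.1}
$$

**The static brane, first derivatives:** Write $\mathcal A\phi=\hat p+\hat q$, where $\hat q=\frac12f_0\phi'$ and $\theta\hat p=\frac32(\hat p-\hat q)$. Then

$$
z^{-3}f_0\phi'(\mathcal A\phi)'=\big[z^{-3}(\hat q^2-\hat p^2)\big]',\qquad\frac{\hat q^2-\hat p^2}z=-\frac23(\hat p^2)'+\frac49z\hat p'^2 .
$$

Multiply the first identity by $1+z^3$, integrate over $[0,1]$, and use the second. The boundary terms cancel, so

$$
\int(1+z^{-3})f_0\phi'(\mathcal A\phi)'=-\frac43\int z\hat p'^2 .
$$

Another integration by parts gives

$$
\int z\phi'(\mathcal A\phi)'=\int z\phi'\hat p'-\frac14\int(1+3z^4)\phi'^2\le2\int z\hat p'^2-\frac18\|\phi'\|^2 .
$$

With the weight $\varpi=z+\frac32(1+z^{-3})f_0$, these combine to

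$$
\int\varpi\,\phi'(\mathcal A\phi)'\le-\tfrac18\|\phi'\|^2. \tag{A.2}
$$

Note that $\varpi$ is bounded below by a positive constant, and that $\int\varpi\phi'^2\le C\|\phi\|_{H^4}^2$ on $X^4$.

**The static brane, highest derivatives:** Let $\psi=\phi^{(k)}$, $\sigma=k-\frac52$ and $\Pi=(\theta+\sigma)^{-1}\psi$. We have

$$
\mathcal T(z^4\phi')=\tfrac12z^4\phi'-\tfrac34z^3\phi+\tfrac98z^3(\theta+\tfrac32)^{-1}\phi ,
$$

and the last term has $H^k$ norm at most $C\|\phi\|_{H^{k-1}}$. Up to an error of that size in $L^2$, it follows that

$$
(\mathcal A\phi)^{(k)}=\tfrac12f_0\psi'-(2k-\tfrac34)z^3\psi-\tfrac34\Pi' .
$$

Multiply by $(1+z)\psi$ and integrate. The first two terms give

$$
-\tfrac14\psi(0)^2-\int\left[\tfrac14f_0+(2k-\tfrac74)(1+z)z^3\right]\psi^2\le-\tfrac14\psi(0)^2-\tfrac14\|\psi\|^2 .
$$

For the third, $\psi=z\Pi'+\sigma\Pi$ implies

$$
\int\psi\Pi'\ge-\frac{\psi(0)^2}{2\sigma},\qquad\int z\psi\Pi'=\|\psi\|^2-\sigma\int\psi\Pi\ge-\frac{\|\psi\|^2}{2\sigma-1}.
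$$

Since $\sigma\ge\frac52$, the three terms sum to at most $-\frac1{16}\|\psi\|^2$. Interpolating the error between $\|\psi\|$ and $\|\phi'\|$, we get

$$
\int(1+z)\psi\,(\mathcal A\phi)^{(k)}\le-\tfrac1{32}\|\psi\|^2+C\|\phi'\|^2. \tag{A.3}
$$

Now define

$$
(\phi,\varphi)_k=\int(1+z)\phi^{(k)}\varphi^{(k)}+M_k\int\varpi\,\phi'\varphi' .
$$

For $M_k$ large, (A.2) and (A.3) give $(\phi,\mathcal A\phi)_k\le-c\|\phi\|_k^2$.

**Variable coefficients:** Let $u(0)=u(1)=0$, and put

$$
\Theta=\|u\|_{C^1}\|\phi\|_k+\|u\|_{C^k}\|\phi'\| .
$$

Interpolating each factor in the Leibniz rule gives

$$
\|u\phi'\|_{H^{k-1}}+\|(u\phi')^{(k)}-(u\psi)'\|\le C\Theta .
$$

The only part of $\partial_z^k\mathcal T(u\phi')$ not bounded by this is

$$
\tfrac12(u\psi)'-\tfrac34(\theta+k-\tfrac32)^{-1}(\theta+1)\frac{u\psi}{z}.
$$

The second term has $L^2$ norm at most $C\|u\|_{C^1}\|\psi\|$. The first, paired with $(1+z)\psi$, integrates by parts with no boundary terms and contributes at most $C\|u\|_{C^1}\|\psi\|^2$.

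Similarly $-(\phi,\theta\phi)_k\le C\|\phi\|_k^2$, because its only boundary term is $-\psi(1)^2$. For $\gamma\ge0$ we have shown that

$$
\big(\phi,\mathcal T[(f_0+u)\phi']-\gamma\theta\phi\big)_k\le(-c+C\gamma)\|\phi\|_k^2+C\Theta\|\phi\|_k. \tag{A.4}
$$

To obtain (4.3), write $g=f\phi'+(f-f_*)B_*'$. The second term is $O(z^4)$ and has $H^k$ norm at most $Cs(1+\|u\|_{C^k})$. Now apply (A.4) and (A.1).

To obtain (4.4), let subscripts show the argument of $f$ and $\gamma$. Then

$$
\mathcal V(\phi,s)-\mathcal V(\Psi,s)=\mathcal T(f_\phi\delta')-\gamma_\phi\theta\delta+\mathcal T\big[(f_\phi-f_\Psi)(\Psi'+B_*')\big]-(\gamma_\phi-\gamma_\Psi)\theta\Psi .
$$

Apply (A.4) to the first two terms. Since $f$ and $\gamma$ are Lipschitz on bounded sets, the other two have norm at most $C(\|\Psi\|_{k+1}+s)\|\delta\|_k$.

## Appendix B: Local existence and uniqueness

Two solutions bounded in $X^6$ with the same data coincide. This follows from (4.4) with $k=5$, the Lipschitz dependence on $s$, and Grönwall's inequality.

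For existence we use the linear growth case of Theorem A of Kato and Lai [20]:

> Let $V\subset H\subset X$ be real separable Banach spaces with dense continuous inclusions. Suppose $H$ is a Hilbert space whose inner product extends to a continuous nondegenerate pairing on $V\times X$. Let $\mathcal G:H\to X$ be weakly sequentially continuous, with $\langle h,\mathcal G(h)\rangle\le C(1+\|h\|_H^2)$ for $h\in V$. Then, for any initial value in $H$, the equation $h_t=\mathcal G(h)$ has a solution on any finite interval. It is weakly continuous in $H$, weakly $C^1$ in $X$, and bounded in $H$ in terms of $C$, the interval and the initial norm.

For $k\ge6$ we take

$$
H=X^k\times\mathbb R,\qquad X=X^{k-1}\times\mathbb R,\qquad V=\{\phi\in X^{k+1}:\phi^{(k)}(0)=\phi^{(k)}(1)=0\}\times\mathbb R .
$$

The pairing is defined by one integration by parts. To see that it is nondegenerate, suppose $\varphi\in X^{k-1}$ annihilates $V$. Taking $\phi^{(k)}$ to be an arbitrary test function shows that $\varphi^{(k)}\in L^2$. Then $\varphi=0$, because $V$ is dense in $H$.

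Let $\mathcal G$ be the vector field (4.2) multiplied by a smooth non-negative cutoff function of $(\|\phi\|_5^2,s)$. We choose the cutoff to be one near the initial value, with compact support contained in $s>0$. On this support $\gamma$ and $\mu$ are bounded, so (4.3) gives the growth condition for every $k$.

The map $\mathcal V$ is bounded from $X^k$ to $X^{k-1}$ on bounded sets, and continuous from $X^{k-1}$ to $X^{k-2}$. Weak sequential continuity therefore follows from the compactness of $X^k\subset X^{k-1}$.

We obtain a solution in each $X^k$. The one in $X^6$ is Lipschitz in time with values in $X^5$. The cutoff thus stays equal to one for a time depending only on bounds for the initial values of $\|\phi\|_6$, $s$ and $1/s$. During this time the solutions for all $k$ coincide, by uniqueness. The common solution is smooth in $z$, and by (4.2) also in $t$. Restarting the construction gives the continuation criterion used in §4.1.

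## References

[1] J. D. Bjorken, Phys. Rev. D 27 (1983) 140.

[2] R. A. Janik and R. Peschanski, hep-th/0512162; R. A. Janik, hep-th/0610144.

[3] M. P. Heller, P. Surówka, R. Loganayagam, M. Spaliński and S. E. Vázquez, arXiv:0805.3774; S. Kinoshita, S. Mukohyama, S. Nakamura and K. Oda, arXiv:0807.3797.

[4] S. Bhattacharyya, V. E. Hubeny, S. Minwalla and M. Rangamani, arXiv:0712.2456; S. Bhattacharyya et al., arXiv:0803.2526.

[5] P. Figueras, V. E. Hubeny, M. Rangamani and S. F. Ross, arXiv:0902.4696.

[6] N. Engelhardt and A. C. Wall, arXiv:1706.02038.

[7] S. Hollands, R. M. Wald and V. G. Zhang, arXiv:2402.00818; W.-T. Fu, M.-F. Ji, Y.-S. Zhou and L.-M. Cao, arXiv:2606.16757.

[8] I. Booth, M. P. Heller and M. Spaliński, arXiv:0910.0748.

[9] M. P. Heller, R. A. Janik and P. Witaszczyk, arXiv:1302.0697.

[10] M. P. Heller and M. Spaliński, arXiv:1503.07514; I. Aniceto, B. Meiring, J. Jankowski and M. Spaliński, arXiv:1810.07130.

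[11] P. M. Chesler and L. G. Yaffe, arXiv:0906.4426.

[12] M. P. Heller, R. A. Janik and P. Witaszczyk, arXiv:1203.0755; J. Jankowski, G. Plewa and M. Spaliński, arXiv:1411.1969.

[13] G. Holzegel and J. Smulevici, arXiv:1103.3672.

[14] J. Dunn and C. Warnick, arXiv:1807.04986.

[15] D. Christodoulou, Commun. Math. Phys. 109 (1987) 613.

[16] M. Dafermos and I. Rodnianski, Invent. Math. 162 (2005) 381.

[17] C. M. Warnick, arXiv:1306.5760.

[18] R. Rougemont et al., arXiv:2105.02378; A. Jansen and B. Meiring, arXiv:2001.07220.

[19] J. Casalderrey-Solana, C. Ecker, D. Mateos and W. van der Schee, arXiv:2011.08194.

[20] T. Kato and C. Y. Lai, J. Funct. Anal. 56 (1984) 15.
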